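\documentclass[11pt]{article}
\usepackage{times,fullpage,amssymb,amsmath,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}

\title{Strongly Polynomial Work-Span Tradeoffs for \\ Shortest Paths with Negative Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that single-source shortest paths (SSSP) on directed graphs with arbitrary real weights reduces, in parallel and in a black-box way, to $n^{o(1)}$ instances with nonnegative weights, each with $n^{1+o(1)}$ vertices and $m^{1+o(1)}$ edges. Such a reduction was previously known only for integer weights. It gives a Las Vegas algorithm for arbitrary real weights with $O(n^{1+o(1)}t^2+m^{1+o(1)})$ work and $\tilde O(n/t)$ span, for any $t\in[1,n]$. This matches the tradeoff of [Hair, Li, Li, and Zhang '26] for \emph{nonnegative} weights.
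\end{abstract}

\section{Introduction}

We study SSSP on a directed graph with $n$ vertices and $m$ edges whose weights are real numbers of either sign. Our algorithms are strongly polynomial: they only add, subtract, and compare weights. We measure them on a PRAM by their \emph{work}, the total number of operations, and their \emph{span}, the number of parallel steps.

For nonnegative weights, Hair, Li, Li, and Zhang~\cite{tradeoff} interpolate between Dijkstra's algorithm and repeated squaring, with $O(n^{1+o(1)}t^2+m^{1+o(1)})$ work and $\tilde O(n/t)$ span.\footnote{We write $\tilde O(\cdot)$ to omit factors polylogarithmic in $n$.} For general weights, only the two extremes are understood. The same authors solve the problem in $m^{1+o(1)}$ sequential time~\cite{bellman}, and Lifshitz~\cite{lifshitz} achieves polylogarithmic span with $\tilde O(mn)$ work. As far as we know, every algorithm with sublinear span does as much work as an all-pairs computation; see Table~\ref{tab:history}.

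We extend the whole tradeoff to negative weights.

\begin{theorem}[Informal version of Theorem~\ref{thm:final}]
For any $t\in[1,n]$, there is a Las Vegas parallel algorithm that, given a directed graph with real weights, computes single-source shortest paths or a negative cycle with $O(n^{1+o(1)}t^2+m^{1+o(1)})$ work and $\tilde O(n/t)$ span.
\end{theorem}

When $m\ge n^{1+\epsilon}$, this gives almost-linear work and span $\tilde O(n^{1-\epsilon/2})$. When $m=O(n)$, span $n^{0.9}$ now costs $n^{1.2+o(1)}$ work instead of $\tilde O(n^2)$. The theorem follows from a general reduction, which is our main result.

\begin{theorem}[Informal version of Theorem~\ref{thm:reduction}]
SSSP with real weights can be solved with $n^{o(1)}$ calls to any algorithm for SSSP with nonnegative real weights, on graphs with $n^{1+o(1)}$ vertices and $m^{1+o(1)}$ edges. The rest of the computation takes $m^{1+o(1)}$ work and $n^{o(1)}$ span.
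\end{theorem}

Thus the two problems have the same randomized work-span tradeoffs, up to subpolynomial factors. We do not improve the tradeoff for nonnegative weights. In particular, we do not decide whether sparse graphs admit almost-linear work and polynomially sublinear span; we show that the answer does not depend on the signs of the weights. Unlike the algorithm of~\cite{tradeoff}, our reduction is randomized.

\begin{table}
\centering
\def\arraystretch{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Algorithm} & \textbf{Work} & \textbf{Span} & \textbf{Restrictions}\\ \hline
parallel Bellman-Ford & $\tilde O(mn)$ & $\tilde O(n)$ & --- \\ \hline
repeated squaring & $\tilde O(n^3)$ & $\tilde O(1)$ & --- \\ \hline
\cite{bhk,ks} & $\tilde O(mn+t^3)$ & $\tilde O(n/t)$ & --- \\ \hline
Lifshitz~\cite{lifshitz} & $\tilde O(mn)$ & $\tilde O(1)$ & --- \\ \hline
Hair et al.~\cite{bellman} & $m^{1+o(1)}$ & sequential & --- \\ \hline
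Hair et al.~\cite{tradeoff} & $O(m^{1+o(1)}+n^{1+o(1)}t^2)$ & $\tilde O(n/t)$ & nonnegative \\ \hline
\textbf{This work} & $O(m^{1+o(1)}+n^{1+o(1)}t^2)$ & $\tilde O(n/t)$ & --- \\ \hline
\end{tabular}
\caption{Strongly polynomial algorithms for SSSP with real weights, where $t\in[1,n]$.}\label{tab:history}
\end{table}

\subsection{Techniques}

We build on the shortcutting method of Li, Li, Rao, and Zhang~\cite{llrz} and its almost-linear version~\cite{bellman}. The method starts with \emph{betweenness reduction}, an idea of Fineman~\cite{fineman}: a recursive call on a sample of the negative edges gives a potential under which negative walks are rare. Each negative edge then receives a threshold, which defines one ball behind the edge and one ahead of it. A new Steiner vertex lets walks jump across both balls using nonnegative edges. Our Section~\ref{sec:between}, including its key counting argument, is adapted from~\cite{llrz,llz,bellman}. The new parts are the following two.

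\paragraph{Thresholds of low congestion.}
In~\cite{bellman}, the balls are grown by truncated runs of Dijkstra's algorithm, and the analysis bounds their \emph{total} size. One ball may still be huge, and one vertex may lie in very many balls. A black-box algorithm cannot be truncated in this way, and we cannot afford one call per ball.

We show that the thresholds can be chosen so that \emph{every} vertex lies in $n^{o(1)}$ balls. This is the same kind of congestion bound that near-lists satisfy in~\cite{kns,tradeoff}, but we obtain it without removing heavy vertices. For any distribution on the vertices, a few multi-source searches give thresholds of low average congestion. We double the probability of the congested vertices and repeat, as in Clarkson's reweighting method~\cite{clarkson}. Each edge then takes the median of its thresholds. Once the congestion is low, group testing recovers all the balls from $n^{o(1)}$ multi-source searches.

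\paragraph{Links.}
Shortcutting multiplies the number of edges by a power of the congestion, and this loss must not compound. The \emph{unfolding lemma} of~\cite{bellman} prevents this by tracing each shortcut back to an original edge through auxiliary negative edges. We turn that idea into a representation of the graph. A Steiner vertex stores only negative \emph{links} to the members of its balls. A shortcut consists of an ordinary edge and at most one link at each end, and its weight is rounded up to zero if necessary. When a change of potential makes a link nonnegative, it becomes an ordinary edge. Shortcuts are regenerated when needed and never become ordinary edges, so each round of shortcutting enlarges the representation only additively.

Regenerating the shortcuts may create new, shorter walks. We therefore do not measure progress by the number of negative edges on a shortest path. We instead discard a random half of the negative edges in each round, and recover their effect afterwards by the hitting-set argument of Ullman and Yannakakis~\cite{uy}.

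\subsection{Related Work}

For \emph{integer} weights of magnitude at most $W$, the scaling algorithm of Bernstein, Nanongkai, and Wulff-Nilsen~\cite{bnw} leads to parallel reductions to nonnegative weights~\cite{ashvinkumar,fischer}. Their overhead grows with $\log W$, so they do not apply to real weights. For real weights, Fineman~\cite{fineman} was the first to beat Bellman-Ford by a polynomial factor. His bound was improved in~\cite{hjq,qt,llrz,llz,khanna,bellman}, all in the sequential setting. Earlier strongly polynomial tradeoffs for nonnegative weights are due to Spencer~\cite{spencer}, Shi and Spencer~\cite{shi}, and Karczmarz, Nadara, and Soko\l owski~\cite{kns}.

\section{Preliminaries}

Let $G_0$ be the input graph, with weight function $w$. We assume that $n\le m\le n^2$ and that $n$ is sufficiently large. Logarithms are in base $2$. We use parallel sorting, prefix sums, and pointer jumping without comment; each takes near-linear work and polylogarithmic span. The \emph{oracle} takes a directed graph with nonnegative real weights and a source, and returns the distances from the source. A \emph{round} is a set of oracle calls that can be made simultaneously.

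A \emph{potential} $\phi$ assigns a real number to each vertex. It gives an edge or walk $e$ from $u$ to $v$ the weight $w_\phi(e)=w(e)+\phi(u)-\phi(v)$. It is \emph{feasible} for a set of edges if $w_\phi\ge0$ on all of them. Given a feasible potential for $G_0$, one oracle call solves SSSP~\cite{johnson}.

Fix an integer $b$ with $2^{\sqrt{\log n}}\le b\le n$, and put $h=\lceil c\log n\rceil$ for a large constant $c$. An event holds \emph{with high probability} if it fails with probability $n^{-\Omega(c)}$. Our recursion operates on the following objects.

\begin{definition}[Linked Graph]\normalfont
A \emph{linked graph} $\G$ is a weighted directed multigraph on a node set $Z$ with three kinds of edges.
\begin{enumerate}
\item \textbf{Plain Edges.} A set $E$ of edges of nonnegative weight.
\item \textbf{Links.} A set $L$ of edges of negative weight, each marked as an \emph{out-link} or an \emph{in-link}.
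\item \textbf{Terminal Edges.} A set $N$ of $k$ edges of arbitrary weight. We write $r=(p_r,q_r)$ for $r\in N$.
\end{enumerate}
We say that $\G$ has \emph{congestion} $C$ if each node is the head of at most $C$ out-links and the tail of at most $C$ in-links. It is \emph{consistent} if $E\cup L\cup N$ has no negative cycle.

The \emph{closure} $A(\G)$ is a nonnegative graph on $Z$. It has one edge for every triple $(o,e,o')$ in which $e=(u,v)$ is a plain edge, $o=(x,u)$ is an out-link, and $o'=(v,y)$ is an in-link. Either link may be absent, in which case it counts as weight $0$ and $x=u$ or $y=v$, respectively. The edge goes from $x$ to $y$ and has weight
\[
\max\{0,\;w(o)+w(e)+w(o')\}.
\]
We call the triple its \emph{witness}.
\end{definition}

Thus $E\subseteq A(\G)$, and congestion $C$ implies $|L|\le 2C|Z|$ and $|A(\G)|\le(C+1)^2|E|$. A closure edge weighs at least as much as the walk formed by its witness. So if $\G$ is consistent, then $A(\G)\cup L\cup N$ has no negative cycle either.

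\begin{problem}\label{prob}
Given a consistent linked graph $\G$, find a potential that is feasible for $A(\G)\cup N$. We call such a potential a \emph{solution} for $\G$.
\end{problem}

A solution need not be feasible for the links. In Sections~\ref{sec:search} to~\ref{sec:elim}, $\G$ is a consistent linked graph of size polynomial in $n$, with $|Z|\le n^2$ and $h<k\le n$. We write $A=A(\G)$.

\section{Using the Oracle to Perform Searches}\label{sec:search}

We use the standard hybrid of Dijkstra's algorithm and Bellman-Ford~\cite{di}.

\begin{lemma}\label{lem:search}
Let $A'$ be a nonnegative graph on $Z$, let $D$ be any set of weighted edges on $Z$, and let $\psi:Z\to\mathbb R\cup\{+\infty\}$. For all $y\in Z$, we can compute the minimum of $\psi(x)+w(W)$ over all $x\in Z$ and all walks $W$ from $x$ to $y$ in $A'\cup D$ that use at most $h$ edges of $D$. This takes $h+1$ oracle calls on graphs with $|Z|+1$ vertices and at most $|A'|+|Z|$ edges, plus $\tilde O(|A'|+|D|+|Z|)$ work and $\tilde O(1)$ span.
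\end{lemma}

\begin{proof}
If no label is finite, there is nothing to do. Otherwise, join a new source to each $x$ with finite label by an edge of weight $\psi(x)-\min\psi$. One oracle call then extends the labels along all walks in $A'$. Now repeat the following $h$ times: relax all edges of $D$ simultaneously, and extend the labels along $A'$ again. After $j$ repetitions, the labels account for exactly the walks with at most $j$ edges of $D$.
\end{proof}

Let $\delta(x,y)$ be the least weight of a walk from $x$ to $y$ in $A\cup L\cup N$ with at most $h$ edges of $L\cup N$, or $+\infty$ if there is none. For a potential $\phi$, put $\delta_\phi(x,y)=\delta(x,y)+\phi(x)-\phi(y)$. For each $r\in N$, define the backward and forward values
\[
B_r(x)=\delta_\phi(x,p_r)\qquad\text{and}\qquad F_r(y)=w_\phi(r)+\delta_\phi(q_r,y).
\]
The pair $(x,y)$ \emph{violates} $r$ under $\phi$ if $B_r(x)+F_r(y)<0$. By consistency, no pair $(x,x)$ violates any $r$.

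A \emph{search} is one application of Lemma~\ref{lem:search} with $A'=A$ and $D=L\cup N$, possibly with all edges reversed. With suitable labels, a single search computes any one of the following.
\begin{enumerate}
\item Given $S\subseteq Z$: the values $\min_{y\in S}F_r(y)$ for all $r\in N$, or the values $\min_{x\in S}B_r(x)$ for all $r\in N$.
\item Given $R\subseteq N$ and real numbers $\eta_r$: the values $\min_{r\in R}(F_r(y)-\eta_r)$ for all $y\in Z$, or the values $\min_{r\in R}(B_r(x)+\eta_r)$ for all $x\in Z$.
\end{enumerate}

\section{Betweenness Reduction}\label{sec:between}

Call a potential \emph{light} if it is feasible for $A$ and, for every nonempty $S\subseteq Z$, at most $bh|S|$ terminal edges are violated by a pair in $S\times S$. If $k\le bh$, the zero potential is light. Otherwise we obtain a light potential from an instance with fewer terminal edges. The first lemma adapts the layered construction of~\cite{llrz,llz} to linked graphs.

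\begin{lemma}\label{lem:layer}
Given $U\subseteq N$, we can build, in near-linear work and $\tilde O(1)$ span, a consistent linked graph $\G_U$ with the following properties.
\begin{enumerate}
\item \textbf{Size Bound.} It has $(2h+1)|Z|$ nodes, at most $(2h+1)(|E|+|Z|+|L|+k)$ plain edges, $|U|$ terminal edges, and the same congestion as $\G$.
\item \textbf{Feasibility.} Any solution for $\G_U$ restricts to a potential $\phi$ on $Z$ that is feasible for $A$ and under which no edge of $U$ is violated.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\max_{e\in L\cup N}|w(e)|$. The node set is $Z\times\{-h,\dots,h\}$, and each layer contains a copy of the plain edges and links of $\G$. For each $j<h$, add the following plain edges: an edge $(z,j)\to(z,j+1)$ of weight $M$ for every $z\in Z$, and an edge $(x,j)\to(y,j+1)$ of weight $w(e)+M$ for every $e=(x,y)\in L\cup N$. For each $r\in U$, add a terminal edge $(p_r,h)\to(q_r,-h)$ of weight $w(r)-2hM$.

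An edge from layer $j$ to layer $j'$ weighs $(j'-j)M$ more than its projection to $\G$. Every cycle therefore projects to a closed walk of the same weight, so $\G_U$ is consistent.

Let $\Phi$ be a solution, and put $\phi(z)=\Phi(z,0)$. The closure $A(\G_U)$ contains a copy of $A$ in each layer, so $\phi$ is feasible for $A$. Fix $r\in U$ and $x,y\in Z$ with $\delta(x,p_r)$ and $\delta(q_r,y)$ finite. The walks attaining these values lift to walks in $A(\G_U)$ from $(x,0)$ to $(p_r,h)$ and from $(q_r,-h)$ to $(y,0)$. Each gains weight $hM$. Joining them by the terminal edge gives $\phi(y)\le\phi(x)+\delta(x,p_r)+w(r)+\delta(q_r,y)$, so $(x,y)$ does not violate $r$.
\end{proof}

The second lemma is the subset betweenness bound of~\cite{bellman}. We include its proof.

\begin{lemma}\label{lem:net}
Let $U$ contain each terminal edge independently with probability $1/b$. With high probability, every potential that is feasible for $A$ and under which no edge of $U$ is violated is light.
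\end{lemma}

\begin{proof}
Fix $S\subseteq Z$ with $|S|=\ell\ge1$, and let $V_S(\phi)$ be the set of terminal edges violated by a pair in $S\times S$. This set is determined by the signs of at most $X=\ell^2k\le n^5$ affine functions of $\phi|_S\in\mathbb R^\ell$. These functions do not depend on $U$. The largest number $f(X,\ell)$ of sign vectors of $X$ affine functions on $\mathbb R^\ell$ satisfies $f(X,\ell)\le f(X-1,\ell)+2f(X-1,\ell-1)$. Hence $f(X,\ell)\le(2X+1)^\ell\le n^{6\ell}$.

A fixed set of more than $bh\ell$ terminal edges is disjoint from $U$ with probability at most $e^{-h\ell}$. There are at most $n^{2\ell}$ choices of $S$, and $\sum_{\ell\ge1}n^{8\ell}e^{-h\ell}=n^{-\Omega(c)}$. So with high probability, $U$ meets every set $V_S(\phi)$ of size more than $bh|S|$. The lemma follows.
\end{proof}

\section{Choosing Thresholds}\label{sec:thresholds}

Fix a light potential $\phi$. A real \emph{threshold} $\eta_r$ for a terminal edge $r$ defines two balls,
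\[
\Out(r)=\{y:F_r(y)<\eta_r\}\qquad\text{and}\qquad\In(r)=\{x:B_r(x)<-\eta_r\}.
\]
They are disjoint, since no pair $(z,z)$ violates $r$. The \emph{load} of a node $z$ is the number of edges $r$ with $z\in\Out(r)\cup\In(r)$. Put
\[
K_1=4bh^3,\qquad K_2=20K_1,\qquad K=32K_2.
\]

\begin{lemma}\label{lem:thresholds}
There is an algorithm that, with high probability, outputs thresholds and balls with the following properties.
\begin{enumerate}
\item \textbf{Congestion.} Every node has load at most $K$.
\item \textbf{Completeness.} For each $r\in N$, the output lists every $y\in\Out(r)$ with the value $F_r(y)$, and every $x\in\In(r)$ with the value $B_r(x)$.
\end{enumerate}
It makes $\tilde O(b)$ searches, in $O(\log n)$ simultaneous batches. Its other steps take $\tilde O(b(|Z|+k))$ work and $\tilde O(1)$ span.
\end{lemma}

\begin{proof}
We first control the average load under a given distribution.

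\begin{claim}\label{claim:average}
Given a probability distribution $\lambda$ on $Z$, one batch of $O(\log n)$ searches yields thresholds such that $\sum_z\lambda(z)\,\mathrm{load}(z)\le K_1$, with high probability.
\end{claim}

\begin{proof}
Let $J=\lceil\log k\rceil$, and draw $2^J$ independent nodes from $\lambda$. For $0\le j\le J$, let $S_j$ be the set of the first $2^j$ draws. Compute
\[
f_j(r)=\min_{y\in S_j}F_r(y)\qquad\text{and}\qquad g_j(r)=\min_{x\in S_j}B_r(x)
\]
for all $j$ and $r$. Let $j(r)$ be the largest $j$ with $f_j(r)+g_j(r)\ge0$. It exists because $S_0$ is a single node. Choose any real $\eta_r$ with $-g_{j(r)}(r)\le\eta_r\le f_{j(r)}(r)$.

Fix $r$ and $j$ with $h/2^j<1$. Sort the nodes by $F_r$, and take the shortest prefix of mass more than $h/2^j$. The set $S_j$ misses this prefix with probability at most $e^{-h}$. If it does not miss, then $\{y:F_r(y)<f_j(r)\}$ lies in the prefix without its last node, and so has mass at most $h/2^j$. The same argument applies to $B_r$. Hence, with high probability, both balls of every $r$ have mass at most $h/2^{j(r)}$.

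If $j(r)=j<J$, then a pair in $S_{j+1}\times S_{j+1}$ violates $r$. Since $\phi$ is light, at most $bh2^{j+1}$ edges have $j(r)=j$. This also holds for $j=J$, because $k\le2^J$. The average load is the total mass of all balls, which is at most
\[
\sum_{j=0}^{J}bh2^{j+1}\cdot\frac{2h}{2^j}=4(J+1)bh^2\le K_1.\qedhere
\]
\end{proof}

Next we detect the nodes of large load without listing their balls.

\begin{claim}\label{claim:mark}
Given thresholds, one batch of $2h$ searches marks a set of nodes that, with high probability, includes every node of load at least $8K_2$ and no node of load at most $K_2$.
\end{claim}

\begin{proof}
Sample $R\subseteq N$ at rate $1/(4K_2)$. Two searches identify all nodes that lie in a ball of some $r\in R$. A node of load at most $K_2$ is such a node with probability at most $1/4$. For a node of load at least $8K_2$, the probability is at least $1-e^{-2}>3/4$. Take $h$ independent samples, and mark the nodes identified by a majority of them. Hoeffding's inequality bounds the error at each node by $e^{-h/8}$.
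\end{proof}

Let $T$ be the least odd integer with $T\ge12\log n$. Give every node an \emph{importance} of $1$, and do the following for $i=1,\dots,T$.
\begin{enumerate}
\item Compute thresholds $\eta^{(i)}$ by Claim~\ref{claim:average}, with $\lambda$ proportional to importance.
\item Apply Claim~\ref{claim:mark} to $\eta^{(i)}$, and double the importance of every marked node.
\end{enumerate}
Finally, let $\eta_r$ be the median of $\eta_r^{(1)},\dots,\eta_r^{(T)}$.

Assume that both claims succeed in every iteration. Marked nodes have load more than $20K_1$, so by Markov's inequality they hold at most $1/20$ of the importance. The total importance at the end is thus at most $n^2(1.05)^T$. It follows that each node is marked at most $2\log n+T\log1.05\le T/4$ times.

Suppose that $z\in\Out(r)$ under the median threshold. Then $z\in\Out(r)$ in every iteration with $\eta_r^{(i)}\ge\eta_r$, and there are at least $T/2$ such iterations. In at least $T/4$ of them, $z$ is unmarked. The same holds for $\In(r)$, using the iterations with $\eta_r^{(i)}\le\eta_r$. The loads of $z$ in its unmarked iterations sum to at most $8K_2T$. Its final load is therefore at most $8K_2T/(T/4)=K$.

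It remains to list the balls. We treat $\Out$, as $\In$ is symmetric. Name the terminal edges by distinct bit strings of length $\lceil\log k\rceil$, and sample $R\subseteq N$ at rate $1/(2K)$. Search from $R$, and for each bit position, search from each of the two parts into which that bit splits $R$. Say that a search \emph{hits} $y$ if it returns a negative value at $y$. Exactly one $r\in R$ has $y\in\Out(r)$ if and only if, for every position, exactly one of the two parts hits $y$. In that case the hits spell the name of $r$, and the search from $R$ returns $F_r(y)-\eta_r$.

Since loads are at most $K$, a given pair $(r,y)$ with $y\in\Out(r)$ is isolated in this way with probability at least $1/(4K)$. So $4Kh$ independent samples, processed in one batch, find every pair with high probability. The number of searches is $O(Kh\log n)=\tilde O(b)$.
\end{proof}

\section{Eliminating Terminal Edges}\label{sec:elim}

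We now use the balls to remove all terminal edges outside a chosen set $N'\subseteq N$. Call numbers $(g(r))_{r\in N'}$ \emph{compatible} if
\begin{equation}\label{eq:compatible}
g(r_2)\le g(r_1)+w(W)+w(r_2)
\end{equation}
for all $r_1,r_2\in N'$ and every walk $W$ from $q_{r_1}$ to $p_{r_2}$ in $A\cup N$ with at most $h$ terminal edges.

\begin{lemma}\label{lem:elim}
Suppose that $\G$ has congestion $C$, and that we are given a light potential $\phi$, the output of Lemma~\ref{lem:thresholds}, and a set $N'\subseteq N$. We can build, in near-linear work and $\tilde O(1)$ span, a consistent linked graph $\G'$ with the following properties.
\begin{enumerate}
\item \textbf{Size Bound.} It has at most $|Z|+3k$ nodes, at most $|E|+|L|+4k$ plain edges, $|N'|$ terminal edges, and congestion $C+K$.
\item \textbf{Compatibility.} Any solution for $\G'$ yields compatible numbers, with $O(k)$ additions.
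\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu=\max_{e\in L\cup N}|w_\phi(e)|$ and $M=(h+1)\mu$. We construct $\G'$ as follows.
\begin{enumerate}
\item \textbf{Reweighting.} Give every edge of $\G$ its weight under $w_\phi$. Plain edges remain nonnegative. Every link or terminal edge that is now nonnegative is \emph{promoted} to a plain edge. The other links remain links of the same kind, and the other terminal edges are deleted.
\item \textbf{Steiner Nodes.} For each $r\in N$ with $w_\phi(r)<0$, add a node $z_r$ and plain edges $(p_r,z_r)$ and $(z_r,q_r)$ of weight $0$. Put
\[
\eta'_r=\max\{w_\phi(r),\min\{\eta_r,0\}\}.
\]
For each $y\in\Out(r)$, add an out-link $(z_r,y)$ of weight $F_r(y)-\eta'_r$ if this is negative. For each $x\in\In(r)$, add an in-link $(x,z_r)$ of weight $B_r(x)+\eta'_r$ if this is negative.
\item \textbf{Survivors.} For each $r\in N'$, add nodes $p'_r$ and $q'_r$, plain edges $(p_r,p'_r)$ and $(q'_r,q_r)$ of weight $M$, and a terminal edge $(p'_r,q'_r)$ of weight $w_\phi(r)-2M$.
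\end{enumerate}
The size bound is immediate. For consistency, reweight $\G$ by $\phi$. Subdivide each negative terminal edge $r$ at $z_r$ into edges of weights $\eta'_r\le0$ and $w_\phi(r)-\eta'_r\le0$, and add the three-edge paths of Step~3. The resulting graph has no negative cycle, and every edge of $\G'$ weighs at least as much as some walk in it with the same endpoints. So $\G'$ is consistent.

The main step is the following claim.

\begin{claim}\label{claim:route}
Let $r_1,r_2\in N'$, and let $W$ be a walk from $q_{r_1}$ to $p_{r_2}$ in $A\cup N$ with at most $h$ terminal edges. Then $A(\G')$ has a walk from $q'_{r_1}$ to $p'_{r_2}$ of weight at most $w_\phi(W)+2M$.
\end{claim}

\begin{proof}
Extend $W$ by the edges $(q'_{r_1},q_{r_1})$ and $(p_{r_2},p'_{r_2})$. We break the extended walk into \emph{steps}, each with a \emph{charge}.
\begin{itemize}
\item Each of the two new edges, and each promoted terminal edge, is one step. Its charge is its weight in $\G'$.
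\item A terminal edge $r$ with $w_\phi(r)<0$ becomes two \emph{anchor steps} $p_r\to z_r\to q_r$. Their charges are $\eta'_r$ and $w_\phi(r)-\eta'_r$.
\item A closure edge $f$ with witness $(o,e,o')$ becomes the steps $o,e,o'$, omitting absent links. Each link is charged its weight under $w_\phi$. The rest of $w_\phi(f)$ is charged to $e$, and this is at least $w_\phi(e)\ge0$.
\end{itemize}
Let $x_0,\dots,x_\ell$ be the resulting sequence of nodes. The \emph{height} $y_i$ of position $i$ is the total charge of the first $i$ steps, so $y_0=0$ and $y_\ell=w_\phi(W)+2M$. A prefix or suffix of the steps coming from $W$ consists of whole closure edges, at most $h$ whole or partial terminal edges, and at most one partial closure edge. Its charge is therefore at least $-(h+1)\mu=-M$. Hence $y_0\le y_i\le y_\ell$ for all $i$.

Call a pair of positions $i<j$ \emph{good} if $y_i\le y_j$ and there is a \emph{pivot} step $(u,v)$, with $i\le u<v=u+1\le j$, such that:
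\begin{enumerate}
\item[(a)] $\G'$ has a plain edge $(x_u,x_v)$ of weight at most $y_v-y_u$;
\item[(b)] $y_u\le y_i$, and either $u=i$ or $\G'$ has an out-link $(x_i,x_u)$ of weight at most $y_u-y_i$;
\item[(c)] $y_v\ge y_j$, and either $v=j$ or $\G'$ has an in-link $(x_v,x_j)$ of weight at most $y_j-y_v$.
\end{enumerate}
For a good pair, $A(\G')$ has an edge $(x_i,x_j)$ of weight at most $\max\{0,y_j-y_i\}=y_j-y_i$. A \emph{drop} is an anchor step of negative charge. A \emph{route} is an increasing sequence of positions from $0$ to $\ell$ in which each consecutive pair is a drop or is good. We also require that an anchor step serve as pivot only for the pair consisting of that step alone. It suffices to find a route with no drops.

\emph{A route exists.} Take every position except the inner end of each link step that was not promoted. A step that is a plain edge of $\G'$ and has nonnegative charge is a good pair by itself; this covers the anchor steps of charge zero and the promoted edges. Every remaining pair that is not a drop comes from a closure edge $f$. It consists of the plain edge $e$ of the witness and those links of the witness that were not promoted. With $e$ as the pivot, (a), (b), and (c) hold.

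We must also check that this pair has nonnegative total charge. Let $f^\circ\in A$ be the closure edge whose witness consists of the steps of the pair. In the \emph{original} weights, let $\tau$ be the weight of these steps, and let $\sigma\le0$ be the weight of the promoted links in the witness of $f$. Then
\[
w(f)-\sigma=\max\{0,\sigma+\tau\}-\sigma\ge\max\{0,\tau\}=w(f^\circ).
\]
Adding the potential difference between the ends of $f^\circ$ shows that the charge is at least $w_\phi(f^\circ)$. This is nonnegative because $\phi$ is feasible for $A$.

\emph{Removing a drop.} Suppose that a route has a drop. One end of the drop is a position $a$ with $x_a=z_r$ for some $r$. Let $j$ be the first position of the route after $a$ with $y_j\ge y_a$, and let $i$ be the last position of the route before $a$ with $y_i\le y_a$. Both exist, since $y_0\le y_a\le y_\ell$. We show that $(a,j)$ and $(i,a)$ are good.

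If $j$ immediately follows $a$ in the route, then $(a,j)$ is not a drop, so it is good. Otherwise, the pair of the route that starts at $a$ is a drop. Then $\eta'_r>w_\phi(r)$, which implies $\eta'_r\le\eta_r$. Let $j^-$ precede $j$ in the route. Since $y_{j^-}<y_a\le y_j$, the pair $(j^-,j)$ is good, and its pivot $(u,v)$ is not an anchor step. As $u\ge j^->a$, we have $x_u\in Z$, and (b) gives $y_u\le y_{j^-}<y_a$.

The part of $W$ from $q_r$ to position $u$ consists of whole closure edges, at most $h-1$ terminal edges, and possibly an initial part of one witness. That part has at most one link and one plain edge. This walk is therefore counted in $\delta_\phi(q_r,x_u)$, and its weight under $w_\phi$ is at most its charge. Hence
\[
F_r(x_u)-\eta'_r\le y_u-y_a<0 .
\]
Since $\eta'_r\le\eta_r$, we get $x_u\in\Out(r)$. So $\G'$ has an out-link $(z_r,x_u)$ of weight at most $y_u-y_a$. Conditions (a) and (c) carry over from $(j^-,j)$, so $(a,j)$ is good with the same pivot.

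The argument for $(i,a)$ is symmetric. If $i$ does not immediately precede $a$, then the pair ending at $a$ is a drop. So $\eta'_r<0$, which implies $\eta'_r\ge\eta_r$. The pair of the route that starts at $i$ is good, and its pivot $(u,v)$ has $v<a$, $x_v\in Z$, and $y_v>y_a$. Thus $B_r(x_v)+\eta'_r\le y_a-y_v<0$. This gives $x_v\in\In(r)$ and the required in-link.

Delete from the route all positions strictly between $i$ and $j$, except $a$. The result is a route with fewer drops. Repeating this proves the claim.
\end{proof}

Let $\phi'$ be a solution for $\G'$, and let $W$ be as in the claim. Feasibility of $\phi'$ on the walk of the claim and on the terminal edge $(p'_{r_2},q'_{r_2})$ gives
\[
\phi'(q'_{r_2})\le\phi'(q'_{r_1})+w_\phi(W)+w_\phi(r_2).
\]
Therefore $g(r)=\phi'(q'_r)+\phi(q_r)$ satisfies~\eqref{eq:compatible}.
\end{proof}

When $N'$ is random, compatible numbers determine a solution for $\G$.

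\begin{lemma}\label{lem:lift}
Let $N'$ contain each terminal edge independently with probability $1/2$. With high probability, one application of Lemma~\ref{lem:search} turns any compatible numbers into a solution for $\G$.
\end{lemma}

\begin{proof}
Let $d$ denote distance in $A\cup N$. Before sampling, fix a simple shortest path for each pair of nodes at finite distance. With probability at least $1-n^52^{-h}$, every $h$ consecutive terminal edges on each of these paths include an edge of $N'$. Assume that this holds.

Put $\Lambda=\sum_{r\in N'}|g(r)|+\sum_{r\in N}|w(r)|$. Let $\psi(z)$ be the minimum of $\Lambda$ and all $g(r)$ with $r\in N'$ and $q_r=z$. The potential $\psi^*(y)=\min_x(\psi(x)+d(x,y))$ is finite and feasible for $A\cup N$. We show that the minimum is attained by a walk with at most $h$ terminal edges. Then Lemma~\ref{lem:search}, with $A'=A$ and $D=N$, computes $\psi^*$.

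Let $x$ attain the minimum for $y$, and let $P$ be the fixed path from $x$ to $y$. If $P$ avoids $N'$, we are done. Otherwise, let $r$ be its last edge in $N'$, and let $P'$ be the prefix of $P$ that ends with $r$. We claim that $g(r)\le\psi(x)+w(P')$. If $\psi(x)=\Lambda$, this holds because $P'$ is simple. If instead $\psi(x)=g(r_0)$ with $q_{r_0}=x$, it follows by applying~\eqref{eq:compatible} to the successive pieces of $P'$ that end with an edge of $N'$. Since $\psi(q_r)\le g(r)$, the suffix of $P$ from $q_r$ also attains the minimum. It has fewer than $h$ terminal edges.
\end{proof}

\section{Putting It All Together}

\begin{theorem}\label{thm:reduction}
For every integer $b$ with $2^{\sqrt{\log n}}\le b\le n$, there are a number $\Gamma=(\log n)^{O(\log n/\log b)}$ and a Las Vegas algorithm that, given $G_0$ and a source $s$, outputs either a negative cycle or the distances and a shortest-path tree from $s$. With high probability, it satisfies the following bounds.
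\begin{enumerate}
\item \textbf{Oracle Calls.} It makes at most $b\Gamma$ calls, in at most $\Gamma$ rounds.
\item \textbf{Size Bound.} Each call is on a graph with at most $n\Gamma$ vertices and $mb^3\Gamma$ edges.
\item \textbf{Overhead.} Outside these calls, it uses at most $mb^4\Gamma$ work and $\Gamma$ span.
\end{enumerate}
\end{theorem}

\begin{proof}
We first turn $G_0$ into a linked graph with no links. Nonnegative edges are plain. For each vertex $u$ with a negative outgoing edge, let $\mu_u$ be the least weight of such an edge. Add a node $u'$ and a terminal edge $(u,u')$ of weight $\mu_u$. Replace each negative edge $(u,v)$ by a plain edge $(u',v)$ of weight $w(u,v)-\mu_u$. The result has at most $2n$ nodes and $n$ terminal edges. It is consistent if $G_0$ has no negative cycle, and any solution for it restricts to a feasible potential for $G_0$.

We solve Problem~\ref{prob} by the following recursive procedure.
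\begin{enumerate}
\item \textbf{Base Case.} If $k\le h$, return the output of Lemma~\ref{lem:search} with $A'=A$, $D=N$, and $\psi=0$.
\item \textbf{Layering.} If $k\le bh$, set $\phi=0$. Otherwise, sample $U\subseteq N$ at rate $1/b$, recursively solve $\G_U$, and obtain $\phi$ from Lemma~\ref{lem:layer}.
\item \textbf{Thresholds.} Compute thresholds and balls by Lemma~\ref{lem:thresholds}.
\item \textbf{Elimination.} Sample $N'\subseteq N$ at rate $1/2$, and recursively solve the graph $\G'$ of Lemma~\ref{lem:elim}.
\item \textbf{Lifting.} Convert the result into compatible numbers, and return the potential of Lemma~\ref{lem:lift}.
\end{enumerate}
We abort the whole run if $|U|>2k/b$, if $|N'|>3k/4$, if some $j(r)$ in Claim~\ref{claim:average} does not exist, if a node appears in more than $K$ listed balls, or if a call is about to return a potential that is not a solution. With these checks, every step is well defined even when the input has a negative cycle.

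\begin{claim}\label{claim:cost}
On any input, one run obeys the three bounds of the theorem. It has at most $n$ recursive calls, each on at most $n^2$ nodes.
\end{claim}

\begin{proof}
A layering step multiplies $k$ by at most $2/b$, and an elimination step multiplies it by at most $3/4$. A path in the recursion tree thus has at most $\rho=O(\log n)$ steps, of which at most $\Delta=O(\log n/\log b)$ are layering steps. A call is identified by the lengths of the runs of elimination steps on its path. So there are at most $(\rho+1)^{\Delta+1}$ calls.

Only elimination increases the congestion, so every instance has congestion $C=\rho K=\tilde O(b)$. Elimination adds at most $3n$ nodes, and layering multiplies the number of nodes by $2h+1$. Every instance therefore has at most
\[
n^*=(2h+1)^\Delta(2+3\rho)n
\]
nodes. Since $\Delta=O(\sqrt{\log n})$, we have $n^*\le n^2$, and there are at most $n$ calls.

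Every instance has at most $2Cn^*$ links. So each step adds $O(Cn^*)$ plain edges, and a layering step then multiplies their number by $2h+1$. The number of plain edges is thus at most $(2h+1)^\Delta(m+O(\rho Cn^*))\le mb(\log n)^{O(\Delta)}$. Each closure is larger by a factor of at most $(C+1)^2$.

By Lemmas~\ref{lem:search} and~\ref{lem:thresholds}, one call makes $\tilde O(b)$ oracle calls in $\tilde O(1)$ rounds. Apart from these and its recursive calls, it uses $\tilde O(1)$ span and work near-linear in $b$ times the size bound for a closure. Summing over the calls proves the claim.
\end{proof}

\begin{claim}\label{claim:correct}
If $G_0$ has no negative cycle, a run returns a feasible potential with high probability.
\end{claim}

\begin{proof}
The base case is correct, because a simple path has at most $k\le h$ terminal edges. Consider any other call on a consistent instance, and recall that it uses fresh randomness. By Chernoff bounds, the two tests on sample sizes pass with high probability: $U$ is sampled only when $k/b>h$, and $N'$ only when $k>h$. The events of Lemmas~\ref{lem:net}, \ref{lem:thresholds}, and~\ref{lem:lift} also hold with high probability.

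Under these events, $\G_U$ is consistent, and any solution for it gives a light potential. Then $\G'$ is consistent, and any solution for it gives a solution for $\G$. The claim follows by induction and a union bound over the at most $n$ calls.
\end{proof}

A run that does not abort certifies that $G_0$ has no negative cycle. One more oracle call then gives the distances from $s$. To get a tree, call the oracle on the edges that are tight for these distances, with unit weights. Each reachable vertex other than $s$ chooses a tight incoming edge whose tail is one unit closer to $s$.

If the run aborts, we extract a cycle by binary search, as in~\cite{lifshitz}. Order the edges of $G_0$. Using $O(\log n)$ further runs, find a prefix of the order for which the run succeeds, such that the run aborts once the next edge $(u,v)$ is added. With high probability, the longer prefix has a negative cycle, and such a cycle must use $(u,v)$. A shortest path from $v$ to $u$ in the shorter prefix then forms a negative cycle with $(u,v)$. We check this, and start over if the check fails. The output is always correct, and the extra logarithmic factor is absorbed into $\Gamma$.
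\end{proof}

Taking $b=\lceil2^{\sqrt{\log n\log\log n}}\rceil$ makes every overhead $2^{O(\sqrt{\log n\log\log n})}$. Taking $b=\lceil n^{\epsilon}\rceil$ for a constant $\epsilon\in(0,1)$ gives only polylogarithmically many rounds, and an overhead of $n^{O(\epsilon)}$ in work.

We finish by instantiating the oracle. Theorem~6.1 of~\cite{tradeoff} states that, for a directed graph with $n$ vertices, $m$ edges, and nonnegative real weights, and for any $t\in[1,n]$, SSSP can be solved deterministically with $O(n^{1+o(1)}t^2+m^{1+o(1)})$ work and $\tilde O(n/t)$ span.

\begin{theorem}\label{thm:final}
Let $G_0$ have arbitrary real weights, let $s$ be a vertex, and let $t\in[1,n]$. There is a Las Vegas parallel algorithm that outputs a negative cycle or shortest paths from $s$. With high probability, it uses $O(n^{1+o(1)}t^2+m^{1+o(1)})$ work and $\tilde O(n/t)$ span.
\end{theorem}

\begin{proof}
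Apply Theorem~\ref{thm:reduction} with $b=\lceil2^{\sqrt{\log n\log\log n}}\rceil$, so that $b$ and $\Gamma$ are $n^{o(1)}$. If $t>n/\Gamma$, then $n^3\le n^{1+o(1)}t^2$, and repeated squaring already meets the bounds.

Otherwise, answer each oracle call with the algorithm of~\cite{tradeoff}. Set its parameter to $t\Gamma^2$, or to the number of vertices in the call if that is smaller. A call then takes $O(n^{1+o(1)}t^2+m^{1+o(1)})$ work and $\tilde O(1+n/(t\Gamma))$ span. There are $n^{o(1)}$ calls in at most $\Gamma$ rounds, and the rest of the reduction takes $m^{1+o(1)}$ work and $\Gamma$ span. Since $\Gamma\le n/t$, the total span is $\tilde O(n/t)$.
\end{proof}

\end{document}
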